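\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\def\co{\colon\thinspace}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\wtQ}{\widetilde{Q}}
\newcommand{\wtW}{\widetilde{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Top}{\mathrm{Top}}

\DeclareMathOperator{\ev}{ev}
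\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Stein fillings in non-positive curvature]{Stein fillings of unit
cotangent bundles in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the unit cotangent bundle of a closed, non-positively curved
manifold of dimension at least three has only one Stein filling up to
diffeomorphism. The same is true for all closed aspherical $3$-manifolds.
The proof computes the degree of an evaluation map on a moduli space of
holomorphic spheres. We find these spheres by inserting the universal cover
of the filling into $\C^n$ along~$\R^n$, and we control them
by an approximate maximum principle.
\end{abstract}

\maketitle

\section{Introduction}
The unit cotangent bundle $M=ST^*Q$ of a closed, connected manifold~$Q$,
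with its canonical contact structure, bounds the Stein domain $W_0=DT^*Q$.
This paper is concerned with the question whether $M$ has any other Stein
fillings. A \emph{Stein filling} is a compact complex manifold $W$ whose
boundary is the regular maximal level set of a strictly plurisubharmonic
function, together with a contactomorphism $\partial W\cong M$.
By \cite[Theorem~13.5]{ciel12}, our results apply equally to Weinstein
fillings.

The answer depends on~$Q$. McDuff~\cite{mcdu90} found a second Stein
filling of $ST^*\RP^2=L(4,1)$, whereas the filling is smoothly unique for
$Q=S^2$ \cite{mcdu90} and $Q=T^2$ \cite{wend10}. For orientable surfaces of
higher genus, Li--Mak--Yasui~\cite{lmy17} and Sivek--Van
Horn-Morris~\cite{sivh17} determined the homology of exact fillings, and
in \cite{sivh17} every Stein filling is shown to be $s$-cobordant to $W_0$
relative to the boundary. These arguments are specific to dimension four.

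In higher dimensions the main tool is the degree method. It goes back to
Eliashberg--Floer--McDuff~\cite{mcdu91} and was developed by
Barth--Geiges--Zehmisch~\cite{bgz19}. One partially compactifies the filling
and shows that holomorphic spheres sweep it out with degree one. Every
homology class of the filling can then be pushed along the spheres into a
standard region, and the $s$-cobordism theorem converts this
information into a diffeomorphism. In \cite{bgz19} the method is applied to
subcritically fillable contact manifolds, among them the stabilised bundles
$S(T^*Q\oplus\C^m)$, $m\geq 1$. The bundle $ST^*Q$ itself is never of this
kind. The model result for it was found independently in \cite{bgm22}
and~\cite{gkz23}.

\begin{thm}[Bowden--Gironella--Moreno, Geiges--Kwon--Zehmisch]
\label{thm:torus}
For $n\geq 3$, each symplectically aspherical filling of $ST^*T^n$ is
diffeomorphic to $T^n\times D^n$.
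\end{thm}

For odd-dimensional spheres see \cite{kwze19,kwob24}, and for
Floer-theoretic approaches to the uniqueness of fillings
see~\cite{zhou22,zhou26,shah26}. The results on tori and spheres rely on
rational curves through every point of a compactification of~$W_0$.
If $Q$ is negatively curved and $\dim Q\geq 3$, there is no such family
to work with: by a theorem of Viterbo and Eliashberg
\cite[Theorem~1.7.5]{egh00}, $Q$ is not a Lagrangian submanifold of any
uniruled symplectic manifold. To our knowledge, the Stein fillings of
$ST^*Q$ have not been classified, even up to homotopy equivalence,
for any hyperbolic manifold $Q$ of dimension at least three.

Our observation is that the missing spheres do exist for the universal cover
of the filling, provided the universal cover $\wtQ$ can be mapped onto
$\R^n$ without stretching large distances.

\begin{defn}
Equip $\wtQ$ with the distance $d$ of a Riemannian metric lifted from~$Q$.
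A map $h\co\wtQ\rightarrow\R^n$ is \textbf{coarsely Lipschitz} if there is a
constant $C$ such that $|h(p)-h(q)|\leq C\bigl(d(p,q)+1\bigr)$ for all
$p,q\in\wtQ$.
\end{defn}

\begin{thm}
\label{thm:homotopy}
Let $Q$ be a closed, connected manifold of dimension $n\geq 3$ that admits a
coarsely Lipschitz diffeomorphism $\wtQ\rightarrow\R^n$. For every Stein
filling $W$ of $ST^*Q$, the identity map of $ST^*Q$ extends to a homotopy
equivalence $W\rightarrow DT^*Q$.
\end{thm}

The proof occupies Section~\ref{section:homotopy}. In
Section~\ref{section:diffeo} we deduce our main result. It covers
all hyperbolic manifolds and all compact locally symmetric spaces of
non-compact type in these dimensions.

\begin{thm}
\label{thm:npc}
Let $Q$ be a closed, connected manifold of dimension $n\geq 3$ that carries
a metric of non-positive sectional curvature. Then every Stein filling of
$ST^*Q$ is diffeomorphic to $DT^*Q$.
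\end{thm}

In dimension three the curvature assumption can be replaced by a
topological one. This is shown in Section~\ref{section:three}.

\begin{thm}
\label{thm:three}
If $Q$ is a closed, connected, aspherical $3$-manifold, then every Stein
filling of $ST^*Q$ is diffeomorphic to $DT^*Q$.
\end{thm}

Here is an outline of the proof of Theorem~\ref{thm:homotopy}.
The boundary of the universal cover $\wtW$ is contactomorphic to the
boundary of a thin tube around $\R^n\subset\C^n$, so we may replace that
tube by~$\wtW$. A complex line of direction $(1,\rmi,0,\ldots,0)$ meets the
tube in a compact set, and hence can be closed up to a sphere.
The difficulty is that the tube itself is not compact. Deformations of these
spheres might run along $\wtW$ to infinity, and after the identification
with $\R^n$ there is no bounded geometry to prevent this.
We show that the Stein structure does prevent it, once $\wtQ$ has been
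contracted so strongly that its fundamental domains have small diameter.

\begin{rem}
The passage from a degree one evaluation map to the homology of a covering,
and the final $s$-cobordism argument, follow~\cite{bgz19}. Contracting a
large cover onto a ball is the idea behind enlargeability in the work of
Gromov and Lawson~\cite{grla83}. Pseudoholomorphic lines in the
universal cover of a torus were studied by Bangert~\cite{bang98}. What is
new here is the gluing in Proposition~\ref{prop:psh} and the estimate in
Proposition~\ref{prop:osc}.
\end{rem}

\begin{rem}
We use the plurisubharmonic function on $W$ in an essential way.
In contrast with Theorem~\ref{thm:torus}, we therefore obtain nothing about
Liouville fillings that are not Stein. Nor do we make any claim about
the symplectomorphism type.
\end{rem}

\section{Proof of Theorem~\ref{thm:homotopy}}
\label{section:homotopy}
\subsection{Levi forms}
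\label{subsection:levi}
For a function $g$ on an almost complex manifold we write
$\rmd^cg=\rmd g\circ J$, and we call $L_g(v)=-\rmd\rmd^cg(v,Jv)$ the Levi
form. The function is (strictly) plurisubharmonic if $L_g$ is
non-negative (positive definite). Plurisubharmonic functions are subharmonic
along $J$-holomorphic curves. If $g$ is strictly plurisubharmonic, then
$-\rmd\rmd^cg$ is a symplectic form taming~$J$.

Let $(Y,\xi)$ be a cooriented contact manifold. An \emph{adapted pair}
$(\alpha,j)$ consists of a positive contact form for $\xi$ and a
complex structure on $\xi$ compatible with~$\rmd\alpha$. Any two adapted
pairs can be joined by a smooth path. A family $(\alpha_r,j_r)$ of
adapted pairs, parametrised by an interval~$I$, defines an almost complex
structure on $I\times Y$ by
\[ J\partial_r=R_r,\qquad J|_{\xi}=j_r,\]
where $R_r$ is the Reeb vector field of~$\alpha_r$. For a tangent vector
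$v=v_1\partial_r+v_2R_r+v_{\xi}$ we set
\[ m^2=v_1^2+v_2^2,\qquad \ell^2=\rmd\alpha_r(v_{\xi},j_rv_{\xi}),
\qquad m,\ell\geq 0.\]
Define the function $\mu$ by $\partial_r\alpha_r=\mu\alpha_r$.
Since $-\rmd^cr=\alpha_r$, a function $g=g(r)$ has Levi form
\begin{equation}
\label{eqn:levi}
L_g(v)=(g''+\mu g')\,m^2+g'\,\ell^2.
\end{equation}

The basic example is $Y=\R^n\times S^{n-1}$, with coordinates
$(\bfx,\theta)$, the contact form $\alpha=\theta\cdot\rmd\bfx$ and the
complex structures
\[ j^{\rho}(\dot{\bfx},\dot{\theta})=
(\rho\,\dot{\theta},-\dot{\bfx}/\rho),\qquad \rho>0,\]
on $\xi=\{\dot{\bfx}\perp\theta\}$. Here
$\ell^2=|\dot{\bfx}|^2/\rho+\rho|\dot{\theta}|^2$ for
$v_{\xi}=(\dot{\bfx},\dot{\theta})$. The map
$(r,\bfx,\theta)\mapsto\bfx-\rmi r\theta$ identifies the almost complex
structure on $(0,\infty)\times Y$ defined by the family $(\alpha,j^r)$ with
the standard complex structure on $\C^n\setminus\R^n$.
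From now on, $Y$ denotes this contact manifold.

\subsection{A completion of the universal cover}
\label{subsection:completion}
Let $W$ be a Stein filling of $M=ST^*Q$. After composing the identification
$\partial W\cong M$ with the fibrewise antipodal map, if necessary, we may
assume that it preserves coorientations.

We first normalise $W$ near its boundary. By Gray stability there is a
collar $(-r_0,0]\times M$ on which the plurisubharmonic function depends
only on $r\in(-r_0,0]$, and on which the complex tangencies of all slices
equal~$\xi$. Keeping this last property and the compatibility on~$\xi$,
we deform the complex structure on the collar into an almost complex
structure $J_W$ that is defined by a constant adapted pair
$(\alpha_W,j_W)$ near $r=0$. The slices remain strictly pseudoconvex.
Composing the plurisubharmonic function with a sufficiently convex
increasing function, see \cite[Lemma~2.7]{ciel12}, we obtain a strictly
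$J_W$-plurisubharmonic function $\psi\leq 0$ on~$W$. Near the boundary it is
a function of $r$ with $\psi(0)=0$ and $\psi',\psi''>0$.

A Stein domain of real dimension $2n$ is obtained from a collar of its
boundary by attaching handles of index at least $n\geq 3$. Hence
\[ \pi_1(W)\cong\pi_1(M)\cong\pi_1(Q)=:\Gamma.\]
Since $W_0\simeq Q$ is aspherical, the identity of $M$ extends to a map
\[ F\co W\longrightarrow W_0,\]
which is an isomorphism on fundamental groups. It therefore suffices to
prove that
\begin{equation}
\label{eqn:goal}
H_k(\wtW)=0\quad\text{for all $k\geq 1$.}
\end{equation}

Choose a smooth map $f\co W\rightarrow Q$, homotopic to the composition of
$F$ with the bundle projection, that equals the projection
$(-r_0,0]\times M\rightarrow Q$ on the collar. Its lift
$\tilde{f}\co\wtW\rightarrow\wtQ$ is proper and $\Gamma$-equivariant, and
$\partial\wtW=ST^*\wtQ$. We keep the notation $J_W,\psi,\alpha_W,j_W$ for
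the lifts of these objects.

Let $h\co\wtQ\rightarrow\R^n$ be a coarsely Lipschitz diffeomorphism, and let
$\delta>0$ be a small parameter. The diffeomorphism $\delta h$ acts on
cooriented contact elements, so it induces a contactomorphism
$\partial\wtW\rightarrow Y$. We use it to form the manifold
\[ X=\wtW\cup_Y\bigl([0,\infty)\times Y\bigr),\]
which deformation retracts onto~$\wtW$. Define
$\bfz=\bfx+\rmi\bfy\co X\rightarrow\C^n$ by
\[ \bfz=\delta h\circ\tilde{f}\;\;\text{on $\wtW$},\qquad
\bfz=\bfx-\rmi r\theta\;\;\text{on $[0,\infty)\times Y$}.\]
This map is continuous and proper, and its real part $\bfx$ is smooth.
It identifies $X\setminus\wtW$ with $\C^n\setminus\R^n$. We have
$|\bfy|=r$ on $[0,\infty)\times Y$ and $\bfy=0$ on~$\wtW$.

Next we define an almost complex structure $J$ on~$X$, depending on a
second small parameter $\eps>0$. Independently of~$\eps$, fix
\begin{itemize}
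\item a path of adapted pairs $(\hat{\alpha}_t,\hat{\jmath}_t)$ on~$Y$,
$t\in[0,1/2]$, that equals $(\alpha_W,j_W)$ for $t\leq 1/4$ and
$(\alpha,j^1)$ near $t=1/2$;
\item a smooth function $\chi\co\R\rightarrow[0,1]$ with $\chi(t)=1$ for
$t\leq 2/3$ and $\chi(t)=0$ for $t\geq 1$.
\end{itemize}
Set $J=J_W$ on~$\wtW$. On $[0,\infty)\times Y$, let $J$ be defined by the
family
\[ (\alpha_r,j_r)=\begin{cases}
(\hat{\alpha}_{r/\eps},\hat{\jmath}_{r/\eps}) &
\text{for $0\leq r\leq\eps/2$},\\
(\alpha,j^{\rho(r)}) & \text{for $r\geq\eps/2$},
\end{cases}\]
where
\[ \sqrt{\rho(r)}=\chi(r/\eps)+\bigl(1-\chi(r/\eps)\bigr)\sqrt{r}.\]
Then $J$ is the standard complex structure of $\C^n$ on
$\{|\bfy|\geq\eps\}$. Notice that the transition takes place in a layer of
width only~$\eps$.

\subsection{Plurisubharmonic approximation}
Consider the compact set
\[ N=\{|\bfx|\leq 2,\ |\bfy|\leq 2\eps\}\subset X.\]
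Let $\PP$ be the compact set of real polynomials on $\R^n$ of degree at
most two whose coefficients lie in $[-2,2]$.

\begin{prop}
\label{prop:psh}
Let $\eta>0$. If $\delta$ is sufficiently small, and $\eps$ is sufficiently
small in dependence on~$\delta$, the following holds.
\begin{itemize}
\item[(a)] There is a smooth function $\Psi$ on $X$ that is strictly
plurisubharmonic on $N\cup\{|\bfy|\geq\eps\}$.
\item[(b)] For each $\varphi\in\PP$ there is a continuous function
$\sigma_{\varphi}\co N\rightarrow\R$ with
\[ |\sigma_{\varphi}-\varphi(\bfx)|\leq\eta\]
that is subharmonic along every $J$-holomorphic curve in~$N$.
\end{itemize}
Both statements remain true, with the same functions, for any almost complex
structure that equals $J$ on $\{|\bfy|\geq\eps\}$ and is sufficiently
$C^1$-close to $J$ on~$N$.
\end{prop}

\begin{proof}
\emph{Step 1: the filling.}
Take a finite partition of unity on $W$ subordinate to evenly covered open
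sets, and lift it to a partition of unity $\{\chi_i\}$ on~$\wtW$.
There are only finitely many $\Gamma$-orbits of functions~$\chi_i$.
Hence their supports have bounded multiplicity, the images of the supports
under $\tilde{f}$ have bounded diameter, and $|L_{\chi_i}|$ is bounded by a
uniform multiple of~$L_{\psi}$. Choose a point $p_i$ in the support of
each~$\chi_i$, and set
\[ \hat{\varphi}=\sum_i\varphi\bigl(\bfx(p_i)\bigr)\,\chi_i.\]
Since $h$ is coarsely Lipschitz, we have
$\varphi(\bfx(p_i))-\varphi(\bfx(p))=O(\delta)$ whenever $p\in N$ lies in the
support of~$\chi_i$. This estimate is uniform in $i$, $p$ and $\varphi\in\PP$.
From $\sum_iL_{\chi_i}=0$ we obtain, at a point $p\in N\cap\wtW$,
\[ L_{\hat{\varphi}}=\sum_i\bigl(\varphi(\bfx(p_i))-\varphi(\bfx(p))\bigr)
L_{\chi_i}.\]
Thus there are constants $C_1,C_2$, independent of $\delta$ and~$\varphi$,
such that on $N\cap\wtW$ the function
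\[ \sigma_0=\hat{\varphi}+C_1\delta\psi\]
is strictly plurisubharmonic and satisfies
$|\sigma_0-\varphi(\bfx)|<C_2\delta$.

Fix $\delta$ with $C_2\delta\leq\eta/2$. In the rest of the proof, $C$ stands
for constants that may depend on~$\delta$, but not on $\eps$ or~$\varphi$.

\emph{Step 2: the layer.}
We claim that on $N\cap\{\eps/4\leq r\leq 2\eps\}$,
\begin{equation}
\label{eqn:error}
|L_{\varphi(\bfx)}(v)|\leq
C\bigl(\eps^{-1}m^2+\eps^{-1}m\ell+\ell^2\bigr).
\end{equation}
For $r\leq\eps/2$ we can write
$\rmd^c\varphi(\bfx)=b_t\,\rmd r+\gamma_t$. The function $b_t$ and the
$1$-form $\gamma_t$ on $Y$ depend smoothly on $t=r/\eps$, and they do not
otherwise involve~$\eps$. So
\[ \rmd\rmd^c\varphi(\bfx)=\rmd_Yb_t\wedge\rmd r+
\eps^{-1}\rmd r\wedge\partial_t\gamma_t+\rmd_Y\gamma_t.\]
The $\partial_r$-components of $v$ and $Jv$ are bounded by~$m$, and their
$Y$-components by $C(m+\ell)$. This gives~\eqref{eqn:error}.

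For $r\geq\eps/2$ we have
$\rmd\bfx\circ J=\theta\,\rmd r+\rho\,\rmd\theta$, and therefore
\[ \rmd\rmd^c\varphi(\bfx)=
\sum_{k,l}\varphi_{x_kx_l}\,\rmd x_l\wedge(\rmd x_k\circ J)
+(\rho'-1)\,\rmd r\wedge(\nabla\varphi\cdot\rmd\theta).\]
Here $\eps/2\leq\rho\leq 1$. On the vectors $v$ and $Jv$, the form $\rmd\bfx$
is bounded by $m+\ell$, and $\rmd\theta$ by $\ell/\sqrt{\rho}$. The
definition of $\rho$ gives
\[ \frac{|\rho'-1|}{\sqrt{\rho}}\leq
2\bigl|(\sqrt{\rho})'\bigr|+\frac{1}{\sqrt{\rho}}\leq C\eps^{-1}.\]
Again \eqref{eqn:error} follows.

\emph{Step 3: the function~$\Psi$.}
Extend $J_W$ to $X$ by the constant pair $(\alpha_W,j_W)$, and extend $\psi$
as a function of $r$ with $\psi',\psi''>0$. By~\eqref{eqn:levi}, $\psi$ is
strictly $J_W$-plurisubharmonic. Choose $\Lambda>0$ such that
$\varphi(\bfx)+\Lambda\psi$ is strictly $J_W$-plurisubharmonic on the compact
set $\{|\bfx|\leq 2,\ |\bfy|\leq 1\}$ for all $\varphi\in\PP$.

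The function $\mu$ in \eqref{eqn:levi} vanishes unless
$\eps/4\leq r\leq\eps/2$. There is a constant $k$, independent of~$\eps$,
such that $\eps|\mu|\leq k-1$ on~$N$. Let $\beta$ be a smooth non-decreasing
function with $\beta(s)=0$ for $s\leq 0$ and $\beta(s)=1$ for $s\geq 1/4$.
Set
\[ g(r)=\eps^{1/3}\int_0^{r/\eps}\beta(s)\,\rme^{ks}\,\rmd s,\qquad
\Psi=\Lambda\psi+g,\]
with $g=0$ on~$\wtW$. Then
\begin{equation}
\label{eqn:small}
\Psi\leq 0\;\;\text{on $\wtW$},\qquad
0\leq\Psi\leq C\eps^{1/3}\;\;\text{for $0\leq r\leq 2\eps$}.
\end{equation}

We show that $\varphi(\bfx)+\Psi$ is strictly plurisubharmonic on $N$ for
small~$\eps$. On $N\cap\{|\bfy|\leq\eps/4\}$ we have $J=J_W$ and
$L_g\geq 0$, so this holds by the choice of~$\Lambda$. On the remaining part
of~$N$, formula~\eqref{eqn:levi} gives
\[ L_g(v)\geq\eps^{-5/3}m^2+\eps^{-2/3}\ell^2,\qquad
L_{\Lambda\psi}(v)\geq -C\eps^{-1}m^2.\]
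In particular, $2\eps^{-7/6}m\ell\leq L_g(v)$. With \eqref{eqn:error} we
conclude that
\[ L_{\varphi(\bfx)+\Psi}\geq\bigl(1-C\eps^{1/6}\bigr)L_g,\]
which is positive definite for small~$\eps$.

Taking $\varphi=0$, we obtain (a) on~$N$. On $\{|\bfy|\geq\eps\}$,
statement (a) follows from \eqref{eqn:levi}, since there $\mu=0$ and
$\Psi',\Psi''>0$.

\emph{Step 4: gluing.}
Put $\sigma_1=\varphi(\bfx)+\Psi+C_2\delta$. Along $N\cap\partial\wtW$ we have
$\sigma_1>\sigma_0$. So the function
\[ \sigma_{\varphi}=\begin{cases}
\max(\sigma_0,\sigma_1) & \text{on $N\cap\wtW$},\\
\sigma_1 & \text{on $N\setminus\wtW$}
\end{cases}\]
is continuous, and it is subharmonic along holomorphic curves.
By~\eqref{eqn:small},
\[ \varphi(\bfx)-C_2\delta\leq\sigma_{\varphi}\leq
\varphi(\bfx)+C_2\delta+C\eps^{1/3}.\]
This proves (b) for small~$\eps$.

Finally, $\sigma_0$, $\sigma_1$ and $\Psi$ are strictly plurisubharmonic on
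compact sets, and $\varphi$ ranges over a compact family. These
conditions persist under $C^1$-small perturbations of~$J$.
\end{proof}

We now fix $\eta>0$ with
\begin{equation}
\label{eqn:eta}
4\sqrt{\eta}+7\sqrt{n}\,\eta\leq 1/8.
\end{equation}
We take $\delta$ and $\eps$ as in the proposition, and require in addition
that
\begin{equation}
\label{eqn:eps}
24\eps<\eta,\qquad 8\,\rme^{-\eta/(6\eps)}\leq\eps.
\end{equation}
The parameter $\delta$ may still be chosen as small as we wish.

\subsection{A partial compactification}
Write $\bfz=(z_1,\ldots,z_n)$, and introduce the linear coordinates
\[ \zeta=z_1+\rmi z_2,\qquad
\bfw=(w_1,\ldots,w_{n-1})=(z_1-\rmi z_2,z_3,\ldots,z_n)\]
on~$\C^n$. We regard them as continuous functions on~$X$. With
$x_*=x_1+\rmi x_2$ we have
\begin{equation}
\label{eqn:real}
|\zeta-x_*|\leq|\bfy|,\qquad
\bigl|\bfw-(\overline{x}_*,x_3,\ldots,x_n)\bigr|=|\bfy|.
\end{equation}
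Consequently,
\begin{equation}
\label{eqn:inN}
\{|\bfw|\leq 1,\ |\bfy|\leq 2\eps\}\subset N\cap\{|\zeta|<2\}.
\end{equation}

Let $B\subset\C^{n-1}$ be the open unit ball. By~\eqref{eqn:inN}, the part of
the open set $\{|\bfw|<1\}\subset X$ where $|\zeta|>2$ is biholomorphic to
$B\times\{|\zeta|>2\}$. We add the divisor $B\times\{\infty\}$ and obtain an
almost complex manifold
\[ Z=\{|\bfw|<1\}\cup\bigl(B\times\{\infty\}\bigr).\]
The subsets $\{|\bfw|\leq c\}\subset Z$ are compact for $c<1$.
For $t\in\{3,-3,\infty\}$, the complex hypersurface $H_t=B\times\{t\}$ is
a closed subset of~$Z$.

\begin{lem}
\label{lem:tame}
There is a symplectic form $\Omega$ on $Z$ that is exact on
$Z\setminus H_{\infty}$ and tames~$J$. It also tames all sufficiently small
perturbations of $J$ as in Proposition~\ref{prop:psh}.
\end{lem}

\begin{proof}
Let $\varrho=|\bfw|^2+\log(1+|\zeta|^2)$. On the set \eqref{eqn:inN} we have
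$\varrho<3$, and for $|\zeta|\geq 5$ we have $\varrho>3.2$. Choose a smooth
convex function $\kappa$ with $\kappa=0$ on $(-\infty,3]$ and $\kappa'=1$ on
$[3.2,\infty)$. Then $\kappa\circ\varrho$ is smooth and plurisubharmonic on
$Z\setminus H_{\infty}$. On $\{|\zeta|\geq 5\}$ it is the potential of a
K\"ahler form that extends, as a K\"ahler form, over~$H_{\infty}$.

Let $\lambda=\lambda(|\zeta|)$ be a cut-off function equal to $1$ for
$|\zeta|\leq 5$ and to $0$ for $|\zeta|\geq 6$. By
Proposition~\ref{prop:psh}~(a), the form
\[ \Omega=-\rmd\rmd^c\bigl(\lambda\Psi+K\,\kappa\circ\varrho\bigr)\]
tames $J$ for a sufficiently large constant~$K$. The last statement holds
because $N$ is compact.
\end{proof}

\subsection{Holomorphic spheres}
In this subsection, $J$ may be replaced by any of the perturbations just
mentioned. The next result is the central estimate.

\begin{prop}
\label{prop:osc}
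Let $u\co\CP^1\rightarrow Z$ be a $J$-holomorphic sphere with
$u\bullet H_{\infty}=1$, parametrised such that $u(\infty)\in H_{\infty}$.
\begin{itemize}
\item[(i)] If $u$ passes through a point with $|\im w_2|>\eps$, then it
parametrises a sphere $\{\bfw\}\times\CP^1$.
\item[(ii)] In every case, $|\bfw\circ u-\bfw(u(\infty))|\leq 1/8$ on~$\CP^1$.
\end{itemize}
\end{prop}

\begin{proof}
We regard $\bfx,\bfy,\zeta,\bfw$ as functions on the domain of~$u$. Let
\[ S=\{|\bfy|\leq\eps\}\subset\CP^1,\qquad O=\CP^1\setminus S.\]
The set $S$ is compact, $\infty\in O$, and $(\bfw,\zeta)$ is holomorphic
on~$O$. If $S$ is empty, then $\bfw$ is constant and there is nothing more to
prove. So we assume $S\neq\emptyset$. Then every component of $O$ has
non-empty boundary, contained in~$S$. The maximum principle gives
$|\im w_2|\leq\eps$ everywhere, which proves~(i).

The map $\zeta\co\CP^1\rightarrow\CP^1$ is continuous, and it is holomorphic
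over the disc $\Delta=\{|\zeta|>2\}\cup\{\infty\}$. By positivity of
intersections it has only one pole, and this pole is simple. Hence $\zeta$ is
biholomorphic over~$\Delta$. It follows that $\zeta$ has degree one, so it is
surjective.

Write $w_1(\infty)=\overline{a}$, where $a=a_1+\rmi a_2$ and $|a|<1$, and
consider the function
\[ P_a=(z_1-a_1)^2+(z_2-a_2)^2=(\zeta-a)(w_1-\overline{a}).\]
It extends holomorphically over the point~$\infty$. Let $G$ be one of the
functions $\pm P_a,\pm z_3,\ldots,\pm z_n$. Thus $G=\varphi(\bfz)$ for some
$\varphi\in\PP$, and $G$ is continuous on $\CP^1$ and holomorphic on~$O$.
We claim that
\begin{equation}
\label{eqn:claim}
\re G\leq c+6\eta\;\;\text{on $\CP^1$},\qquad\text{where $c=\re G(\infty)$}.
\end{equation}

\emph{Step 1: $G$ is almost real.}
On $S$ we have $|\bfx|\leq 2$ and $|\bfy|\leq\eps$, and therefore
$|\im G|\leq 6\eps$. By the maximum principle, this bound holds on all
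of~$\CP^1$. Over $\Delta$ we may regard $G$ as a holomorphic function of
$2/\zeta$ on the unit disc. The Borel--Carath\'eodory inequality and
\eqref{eqn:eps} give
\[ |G-G(\infty)|\leq 24\eps<\eta\qquad\text{for $|\zeta|\geq 4$}.\]
Hence on $\{\re G\geq c+\eta\}$ we have $|\zeta|<4$, and so
$|\bfy|\leq|\bfz|\leq 3$.

\emph{Step 2: where $\re G$ is large, $u$ stays in~$N$.}
The function
\[ E=8\re\exp\Bigl(-\frac{G-c-\eta}{6\eps}\Bigr)\]
is harmonic on~$O$. As $|\im G|\leq 6\eps$ and $\cos 1>1/2$, it satisfies
\[ 4\exp\Bigl(-\frac{\re G-c-\eta}{6\eps}\Bigr)\leq E\leq
8\exp\Bigl(-\frac{\re G-c-\eta}{6\eps}\Bigr)\]
on~$\CP^1$. The function $|\bfy|-E$ is subharmonic on the open set
$O\cap\{\re G>c+\eta\}$. At a boundary point of this set, either
$|\bfy|=\eps$, or $\re G=c+\eta$ and $E\geq 4>|\bfy|$. Therefore
$|\bfy|\leq\eps+E$ on this set. With \eqref{eqn:eps} we obtain
\[ |\bfy|\leq 2\eps\qquad\text{on $\{\re G\geq c+2\eta\}$}.\]
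By~\eqref{eqn:inN}, the set $\{\re G\geq c+2\eta\}$ is mapped into~$N$.

\emph{Step 3: the approximate maximum principle.}
On $N$ we have $|\re G-\varphi(\bfx)|\leq|\bfy|^2\leq\eta$, and hence
$|\sigma_{\varphi}-\re G|\leq 2\eta$. The open set
$\{\re G>c+2\eta\}\subset\CP^1$ does not contain~$\infty$. On it, the function
$\sigma_{\varphi}\circ u$ is subharmonic, with boundary values at most
$c+4\eta$. So $\re G\leq c+6\eta$ on this set, which
proves~\eqref{eqn:claim}.

\emph{Step 4: conclusion.}
Applying \eqref{eqn:claim} to $\pm z_j$ and using Step~1, we find
\[ |z_j-z_j(\infty)|\leq 7\eta\qquad\text{for $j=3,\ldots,n$}.\]
Applying it to $\pm P_a$, we see that any two values of $\re P_a$ differ by
at most~$12\eta$. Since $\zeta$ takes the value~$a$, the function $P_a$ has a
zero. Thus $|\re P_a|\leq 12\eta$ on~$\CP^1$. On $S$ this implies
\[ |x_*-a|^2=\re P_a+y_1^2+y_2^2\leq 12\eta+\eps^2.\]
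By~\eqref{eqn:real}, we get $|w_1-\overline{a}|\leq 4\sqrt{\eta}$ on~$S$, and
by the maximum principle the same bound holds on~$O$. Statement (ii) now
follows from~\eqref{eqn:eta}.
\end{proof}

\begin{rem}
The choice of $P_a$ has a geometric reason. The part $\{|\zeta-a|\geq s\}$ of
the conic $\{P_a=s^2\}\subset\C^2$ is a holomorphic disc through $H_{\infty}$
with boundary on a circle of radius $s$ in~$\R^2$. One has to exclude
spheres that consist, approximately, of such a disc and a large membrane
inside~$\wtW$. This is what Proposition~\ref{prop:psh}~(b) achieves.
\end{rem}

\subsection{The evaluation map}
The spheres $\{\bfw\}\times\CP^1$ with $\im w_2>\eps$ lie in the region where
$J$ is standard. They represent a class $A\in H_2(Z)$ with $c_1(A)=2$ and
$A\bullet H_t=1$. Let $\MM$ be the space of $J$-holomorphic spheres
$u\co\CP^1\rightarrow Z$ such that
\begin{itemize}
\item[(M1)] $[u]=A$;
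\item[(M2)] $u(t)\in H_t$ for $t\in\{3,-3,\infty\}$.
\end{itemize}
A sphere in the class $A$ meets each $H_t$ exactly once and transversely.
So it is simple, and it has a unique parametrisation satisfying~(M2).

If such a sphere avoids the open set $\{|\bfy|<\eps\}$, it is of the form
$\{\bfw\}\times\CP^1$, with trivial holomorphic normal bundle, and hence
regular. All other spheres in the class $A$ become regular after a generic
small perturbation of $J$ on that open set, see \cite[Chapter~3]{mcsa04}. We
fix such a perturbation. Then $\MM$ is an oriented manifold of dimension
$2n+2c_1(A)-6=2n-2$. Since $u^{-1}(H_{\infty})=\{\infty\}$ for $u\in\MM$, we
have an evaluation map
\[ \ev\co\MM\times\C\longrightarrow X,\qquad (u,t)\longmapsto u(t).\]

The set $\{|\bfw|<1/2\}\setminus\wtW$ is the complement of $\R^n$ in a convex
open subset of~$\C^n$, so it is connected. Let $U$ be the component of
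$\{|\bfw|<1/2\}\subset X$ that contains it.

\begin{prop}
\label{prop:ev}
The map $\ev\co\ev^{-1}(U)\rightarrow U$ is proper and has degree~$\pm 1$.
\end{prop}

\begin{proof}
Let $(u_{\nu},t_{\nu})$ be a sequence such that the points $u_{\nu}(t_{\nu})$
lie in a compact subset of~$U$. By Proposition~\ref{prop:osc}~(ii), all
$u_{\nu}$ have their image in the compact set $\{|\bfw|\leq 3/4\}\subset Z$.
They all have the same $\Omega$-area. So a subsequence converges to a stable
map with three marked points, see \cite[Chapter~5]{mcsa04}.

Every non-constant sphere in $Z$ meets $H_{\infty}$, because $\Omega$ is exact
on the complement. No such sphere is contained in $H_{\infty}\cong B$, so the
intersection number is positive. As $A\bullet H_{\infty}=1$, the stable map
has exactly one non-constant component. If there were constant components,
one of them would carry two of the marked points. This is impossible, since
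the $H_t$ are disjoint. Hence the subsequence converges in $C^{\infty}$ to
some $u\in\MM$. The $t_{\nu}$ cannot accumulate at~$\infty$, because
$u(\infty)\in H_{\infty}$. This proves properness.

By Proposition~\ref{prop:osc}~(i), $\ev$ is a diffeomorphism over the
non-empty open set $U\cap\{\im w_2>\eps\}$. Since $U$ is connected, the degree
is~$\pm 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
We have to verify~\eqref{eqn:goal}. Given a singular $k$-cycle in~$\wtW$,
$k\geq 1$, choose a compact, connected set $K\subset\wtW$ that contains it and
meets $\partial\wtW$. Carry out the construction above with $\delta$ so small
that $|\bfx|<1/2$ on~$K$. On $\wtW$ we have $|\bfw|=|\bfx|$, so $K\subset U$.

A proper map of degree $\pm 1$ onto a connected oriented manifold is
surjective on homology; a right inverse is provided by Poincar\'e duality for
compactly supported cohomology. By Proposition~\ref{prop:ev}, the class of our
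cycle in $H_k(X)$ therefore lies in the image of
\[ \ev_*\co H_k(\MM\times\C)\longrightarrow H_k(X).\]
On the other hand, $\ev$ is homotopic to the map $(u,t)\mapsto u(3)$, which
by (M2) takes values in the ball $B\times\{3\}$. So $\ev_*=0$, and the cycle
bounds in $X\simeq\wtW$.

Thus $\wtW$ is simply connected and acyclic, hence contractible. The map
$F\co W\rightarrow W_0$ is then a $\pi_1$-isomorphism between aspherical
manifolds, and so a homotopy equivalence.
\end{proof}

\section{Proof of Theorem~\ref{thm:npc}}
\label{section:diffeo}
Let $Q$ and $W$ be as in Theorem~\ref{thm:homotopy}, with
$\Gamma=\pi_1(Q)$. We continue to write $F\co W\rightarrow W_0$ for the
homotopy equivalence that restricts to the identity on~$M$.

\begin{lem}
\label{lem:s-cob}
Suppose that $\Wh(\Gamma)=0$. If $e\co Q\rightarrow\mathrm{Int}(W)$ is an
embedding and a homotopy equivalence, with normal bundle~$\nu$, then $W$ is
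diffeomorphic to the disc bundle $D(\nu)$.
\end{lem}

\begin{proof}
Let $V$ be the complement in $W$ of the interior of a tubular neighbourhood
$D(\nu)$. This is a cobordism from the sphere bundle $S(\nu)$ to~$M$. Since
$e(Q)$ has codimension $n\geq 3$, the inclusions of $S(\nu)$ and $M$ into $V$
are isomorphisms on fundamental groups. By excision,
\[ H_*\bigl(V,S(\nu);\Z[\Gamma]\bigr)\cong
H_*\bigl(W,D(\nu);\Z[\Gamma]\bigr)=0.\]
So $S(\nu)\rightarrow V$ is a homotopy equivalence, and the corresponding
relative cohomology with coefficients in $\Z[\Gamma]$ vanishes as well. By
Poincar\'e--Lefschetz duality, $H_*(V,M;\Z[\Gamma])=0$. Hence $V$ is an
$h$-cobordism of dimension $2n\geq 6$. It is a product by the $s$-cobordism
theorem.
\end{proof}

\begin{prop}
\label{prop:chi0}
If $\Wh(\Gamma)=0$ and $\chi(Q)=0$, then $W$ is diffeomorphic to~$W_0$.
\end{prop}

\begin{proof}
There is a section of $M\rightarrow Q$. Pushing it into a collar of
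$\partial W$, we obtain an embedding $e$ such that $F\circ e$ is homotopic
to the zero section. Thus $e$ is a homotopy equivalence. Its normal bundle is
that of the corresponding graph in~$W_0$, which is $T^*Q$. Now apply
Lemma~\ref{lem:s-cob}.
\end{proof}

When $\chi(Q)\neq 0$, the normal bundle cannot be read off from the boundary.
We determine it with the help of the following theorem of Farrell and
Jones~\cite{fajo93}; see also~\cite{balu12}. If $\Gamma$ is the fundamental
group of a closed, non-positively curved manifold, then $\Wh(\Gamma)=0$, and
the assembly maps $H_k(B\Gamma;\mathbf{L})\rightarrow L_k(\Z[\Gamma])$ for the
periodic $L$-theory spectrum $\mathbf{L}$ are isomorphisms.

\begin{lem}
\label{lem:homeo}
If $Q$ is non-positively curved, then $F$ is homotopic relative to $M$ to a
homeomorphism.
\end{lem}

\begin{proof}
The manifold $W_0$ is oriented, has dimension $2n\geq 6$, and is a model
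for~$B\Gamma$. Its topological structure set relative to the boundary lies in
the surgery exact sequence~\cite{rani92}
\begin{multline*}
H_{2n+1}(B\Gamma;\mathbf{L}\langle 1\rangle)\longrightarrow
L_{2n+1}(\Z[\Gamma])\longrightarrow\mathcal{S}_{\partial}(W_0)\\
\longrightarrow H_{2n}(B\Gamma;\mathbf{L}\langle 1\rangle)\longrightarrow
L_{2n}(\Z[\Gamma]).
\end{multline*}
Since $B\Gamma\simeq Q$ has dimension~$n$, the homology groups with
coefficients in $\mathbf{L}$ and in its connective cover
$\mathbf{L}\langle 1\rangle$ agree in degrees greater than~$n$. So the first
and the last map are isomorphisms, and $\mathcal{S}_{\partial}(W_0)$ is a
single point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:npc}]
By the Cartan--Hadamard theorem and Rauch's comparison theorem, the inverse
of the exponential map at a point of $\wtQ$ is a $1$-Lipschitz diffeomorphism
onto~$\R^n$. So Theorem~\ref{thm:homotopy} applies. Since $\Wh(\Gamma)=0$,
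Proposition~\ref{prop:chi0} settles the case of odd~$n$. Assume that $n$ is
even.

Choose $e\co Q\rightarrow\mathrm{Int}(W)$ such that $F\circ e$ is homotopic to
the zero section. By Haefliger's theorem~\cite{haef62}, a $\pi_1$-surjective
map from a closed, connected $n$-manifold to a connected $2n$-manifold,
$n\geq 3$, is homotopic to an embedding. So we may assume that $e$ is an
embedding. By Lemma~\ref{lem:s-cob}, it remains to show that its normal bundle
$\nu$ is isomorphic to~$T^*Q$.

The bundles $TW$ and $F^*TW_0$ are identified along~$M$. Their difference is
classified by a map $d\co W/M\rightarrow BO$. By Lemma~\ref{lem:homeo}, this
map becomes null-homotopic in $B\Top$. The space $W/M\simeq W_0/M$ is the Thom
space of~$T^*Q$, so up to homotopy it is a $CW$ complex with $n$-skeleton~$S^n$.
The homomorphism $\pi_n(BO)\rightarrow\pi_n(B\Top)$ is injective, see
\cite[Essay~V]{kisi77}. Hence $d$ is null-homotopic on the $n$-skeleton. The
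map $Q\rightarrow W\rightarrow W/M$ can be deformed into that skeleton. It
follows that $e^*TW=TQ\oplus\nu$ is stably isomorphic to $TQ\oplus T^*Q$.
Bundles of rank $n+1$ over $Q$ are in the stable range, so
\begin{equation}
\label{eqn:stable}
\nu\oplus\R\cong T^*Q\oplus\R.
\end{equation}

Write $\Z^w$ for the orientation system of~$Q$. The Euler class of $\nu$ in
$H^n(Q;\Z^w)\cong\Z$ is, up to sign, the self-intersection number of the class
$e_*[Q]\in H_n(W;\Z^w)$. Since $F$ is a homotopy equivalence of pairs, this
number agrees with the self-intersection number of the zero section
in~$W_0$. After composing \eqref{eqn:stable} with a reflection of the summand
$\R$, if necessary, we may therefore assume that the Euler classes of $\nu$
and $T^*Q$ correspond to each other.

By~\eqref{eqn:stable}, $\nu$ and $T^*Q$ are the orthogonal complements of two
sections of the $S^n$-bundle $S(T^*Q\oplus\R)$. The only obstruction to a
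homotopy between these sections is their difference class in
$H^n(Q;\Z^w)\cong\Z$. The Euler classes of the complements differ by
$\chi(S^n)=2$ times this class, up to sign. Thus the sections are homotopic,
and $\nu\cong T^*Q$.
\end{proof}

\section{Three-manifolds}
\label{section:three}
Not every closed aspherical $3$-manifold admits a metric of non-positive
curvature. However, the hypothesis of Theorem~\ref{thm:homotopy} only involves
the large-scale geometry of the universal cover.

\begin{lem}
\label{lem:three}
If $Q$ is a closed, connected, aspherical $3$-manifold, there is a coarsely
Lipschitz diffeomorphism $\wtQ\rightarrow\R^3$.
\end{lem}

\begin{proof}
Passing to a double cover, we may assume that $Q$ is orientable. By the
geometrisation theorem, see~\cite{afw15}, $Q$ either carries one of the
geometries $\mathbb{H}^3$, $\mathbb{E}^3$, $\mathbb{H}^2\times\R$,
$\widetilde{\mathrm{SL}}_2$, $\mathrm{Nil}$, $\mathrm{Sol}$, or it is a
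non-geometric Haken manifold.

The first three geometries are non-positively curved. The metric of
$\widetilde{\mathrm{SL}}_2$ can be written as
\[ \frac{\rmd u^2+\rmd v^2}{v^2}+\Bigl(\rmd t+\frac{\rmd u}{v}\Bigr)^2,
\qquad v>0,\]
which is bi-Lipschitz equivalent to the product metric on
$\mathbb{H}^2\times\R$. For $\mathrm{Nil}$, with the metric
$\rmd u^2+\rmd v^2+(\rmd t-u\,\rmd v)^2$, we take
\[ h=\Bigl(u,\,v,\,\arsinh\frac{t}{\sqrt{1+u^2}}\Bigr).\]
For $\mathrm{Sol}$, with the metric
$\rme^{-2t}\rmd u^2+\rme^{2t}\rmd v^2+\rmd t^2$, we take
\[ h=\bigl(\arsinh(\rme^{-t}u),\,\arsinh(\rme^{t}v),\,t\bigr).\]
Both maps are diffeomorphisms onto~$\R^3$. The argument $s$ of each $\arsinh$
satisfies $|\rmd s|\leq 1+|s|$, so both maps have bounded differential.

Finally, Kapovich and Leeb \cite[Theorem~1.1]{kale98} proved that the
universal cover of a closed Haken manifold that is neither $\mathrm{Nil}$ nor
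$\mathrm{Sol}$ is bi-Lipschitz homeomorphic to the universal cover of a
closed, non-positively curved $3$-manifold. This gives a Lipschitz
homeomorphism $\wtQ\rightarrow\R^3$. In dimension three it can be uniformly
approximated by a diffeomorphism~\cite{munk60}, and any such approximation
is coarsely Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:three}, Theorem~\ref{thm:homotopy} applies to~$Q$. The group
$\pi_1(Q)$ is torsion-free and satisfies the Farrell--Jones
conjecture~\cite{bfl14}, so its Whitehead group vanishes. Since $\chi(Q)=0$,
the theorem follows from Proposition~\ref{prop:chi0}.
\end{proof}

\end{document}
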